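\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,a4wide}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}
\newtheorem{defi}{Definition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}_2(\R)}

\title{Filling Times and Translation Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The time needed by all the trajectories in a given direction to become $1/n$--dense in a translation surface is studied from a metrical point of view. On every surface of genus $g$, and in almost every direction, a time $n\log n\,(\log\log n)^{2g-1+\delta}$ is shown to suffice for all large $n$, whereas a time $n\log n\log\log n$ does not. The exponent $2g-1$ is optimal in each genus. For lattice surfaces, a complete Khintchine type zero--one law is established. It depends on the way cylinders intersect, and it differs from the law of the torus already for a surface made of three squares. Applications to rational billiards are given.
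\end{abstract}

\section{Introduction and statement of the results}

Let $X$ denote a compact translation surface of genus $g\ge 1$.

A classical theorem of Katok and Zemlyakov~\cite{KZ} states that every infinite trajectory is dense in $X$ as soon as its direction $\theta$ is not that of a saddle connection. How long this takes is measured by the \emph{filling time}
\[
T(\theta,n):=\sup\left\{\mathrm{length}(J)\;:\;J \mbox{ is a segment in direction }\theta\mbox{ missing some open ball of radius }1/n\right\}.
\]
For reasons of area, $T(\theta,n)\gg n$. On the torus, $T(\theta,n)/n$ is governed by the partial quotients of the slope, and the Borel--Bernstein theorem gives a complete metrical answer: for a non--decreasing $\varphi$, the inequality $T(\theta,n)\le n\varphi(n)$ holds for all large $n$ in almost every or in almost no direction according as $\sum 1/(n\varphi(n))$ converges or diverges. A symbolic form of this law goes back to Morse and Hedlund~\cite{MH}.

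In higher genus, a time--quantitative form of the Katok--Zemlyakov theorem has been sought by Beck, Chen and Yang~\cite{BCY,BC}. Beck and Chen~\cite{BC} proved that, on a square--tiled surface, $T(\theta,n)\ll n$ exactly when the slope is badly approximable; see also Southerland~\cite{Sou}. Such directions form a null set. This paper deals with typical directions, for which the order of $T(\theta,n)$ had not been determined.

The following notation is used throughout. The set of cone points of $X$ is $\Sigma$ (one point is marked if $g=1$), and a \emph{segment} is a compact straight segment disjoint from $\Sigma$. Lebesgue measure is denoted by $\lambda$. The function $\varphi:[1,\infty)\to[2,\infty)$ is non--decreasing, and
\[
\cU(\varphi):=\left\{\theta\;:\;T(\theta,n)\le n\varphi(n)\mbox{ for all large real } n\right\},
\qquad
\cS_j(\varphi):=\sum_{n=1}^{\infty}\frac{(\log\varphi(n))^{j}}{n\,\varphi(n)}\cdotp
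\]

\subsection{The theory for arbitrary surfaces}

The first result requires no assumption on $X$.

\begin{thm}\label{general}
For every translation surface of genus $g$, the set $\cU(\varphi)$ is
\[
\begin{cases}
\mbox{null} & \mbox{if }\ \cS_0(\varphi)=\infty,\\
\mbox{of full measure} & \mbox{if }\ \cS_{2g-2}(\varphi)<\infty.
\end{cases}
\]
\end{thm}

\begin{coro}\label{loglaw}
For almost every $\theta$ and every $\delta>0$, one has $T(\theta,n)\le n\log n\,(\log\log n)^{2g-1+\delta}$ for all large $n$, while $T(\theta,n)>n\log n\log\log n$ for arbitrarily large $n$. In particular,
\[
\limsup_{n\to\infty}\frac{\log\left(T(\theta,n)/n\right)}{\log\log n}=1.
\]
\end{coro}

The divergent half of Theorem~\ref{general} follows quickly from the Khintchine theorem for cylinders due to Chaika~\cite{Cha} and to Marchese, Trevi\~no and Weil~\cite{MTW}. The novelty is the convergent half. For a given surface which is not square--tiled, earlier estimates were at the scale of powers of $n$: the work of Athreya and Forni~\cite{AF} implies $T(\theta,n)\le n^{O(1)}$ almost everywhere, and Kim, Marchese and Marmi~\cite{KMM} bound hitting times by $n^{1+o(1)}$ almost everywhere when $g=2$ and there is one cone point. Distortion estimates with an unspecified logarithmic loss are known for \emph{typical} interval exchanges~\cite{AGY}, but they do not apply to a prescribed surface, nor therefore to billiards.

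\subsection{The theory for lattice surfaces}

Recall that $X$ is a \emph{lattice surface} if the derivatives of its orientation--preserving affine automorphisms form a lattice $\Gamma$ in $\SL$. Square--tiled surfaces and the unfoldings of regular polygons are examples. On such a surface, the direction of any saddle connection is \emph{periodic}, that is, it decomposes $X$ into cylinders~\cite{Vee}. Cylinders are always taken to be open and maximal, and directions are unoriented.

\begin{defi}\label{defk}
Let $\theta_1,\dots,\theta_j$ ($j\ge2$) be periodic directions with $\theta_i\ne\theta_{i+1}$. A cylinder $C$ in direction $\theta_1$ is \emph{linked} to a cylinder $C'$ in direction $\theta_j$ if there are cylinders $C=C_1,C_2,\dots,C_j=C'$, with $C_i$ in direction $\theta_i$, such that $C_i\cap C_{i+1}\neq\emptyset$ for all $i<j$. The sequence $(\theta_1,\dots,\theta_j)$ is \emph{obstructed} if some $C$ is not linked to some $C'$.

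The largest length of an obstructed sequence is denoted by $k(X)$, with $k(X):=1$ if there is none.
\end{defi}

This integer settles the metrical problem completely.

\begin{thm}\label{lattice}
Let $X$ be a lattice surface of genus $g$. Then $k:=k(X)\le 2g-1$, and the set $\cU(\varphi)$ is
\[
\begin{cases}
\mbox{null} & \mbox{if }\ \cS_{k-1}(\varphi)=\infty,\\
\mbox{of full measure} & \mbox{if }\ \cS_{k-1}(\varphi)<\infty.
\end{cases}
\]
\end{thm}

\begin{rem}\leavevmode
\begin{itemize}
\item Every positive integer occurs as $k(X)$, and the value $2g-1$ occurs in each genus (Proposition~\ref{stairs}). The exponent $2g-2$ in Theorem~\ref{general} is therefore optimal.

\item When $g\ge2$, a power of $\log\varphi$ separates the two conditions in Theorem~\ref{general}. No criterion depending only on the genus can close this gap, since the values $k=2g-2$ and $k=2g-1$ both occur. The exact law of an individual non--lattice surface is not determined here.

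\item The series $\cS_{k-1}$ corresponds to products of $k$ consecutive partial quotients; see Kleinbock and Wadleigh~\cite{KW} for $k=2$ and Huang, Wu and Xu~\cite{HWX} in general. On a square--tiled surface, the argument of~\cite{BC} bounds $T(\theta,n)/n$ by such a product, with a number of factors growing with the number of squares. Together with~\cite{HWX}, this gives a sufficient condition of the above shape, but neither the correct exponent nor a converse.

\item That two successive large partial quotients can combine to delay a trajectory was discovered in~\cite{KMM}, in the study of hitting exponents on a null set of directions. Marchese~\cite{Mar} showed that an intersection property rules this out.
\end{itemize}
\end{rem}

Theorem~\ref{general} is proved in Section~\ref{secgeneral} and Theorem~\ref{lattice} in Section~\ref{seclattice}. Billiards and square--tiled surfaces are treated in Section~\ref{secappli}.

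\section{Proofs of the results related to arbitrary surfaces}\label{secgeneral}

Some conventions are first adopted for the rest of the paper. Implicit constants may depend on $X$. By condensation, for any $c>0$ the series $\cS_j(\varphi)$ converges if, and only if, $\sum_i(\log\varphi(c2^i))^j/\varphi(c2^i)$ does. Rescaling is thus harmless, and $X$ is assumed to have area one. The length of its shortest saddle connection is denoted by $\ell$. It bounds from below the length of any closed curve which is not null--homotopic.

After a rotation, it is enough to consider the directions $(s,1)$ with $s\in[0,1]$, for which the filling time is written $T(s,n)$. The countably many directions of saddle connections and of closed geodesics are discarded. The \emph{height} of a segment is its vertical extent; in direction $(s,1)$, it is at least $1/\sqrt2$ times the length. For large $n$, every ball of radius $1/n$ contains a horizontal segment of length $1/(2n)$.

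Finally, if $T(s,n)>n\varphi(n)$ with $2^i\le n<2^{i+1}$, then $T(s,2^{i+1})>2^{i+1}\varphi(2^i)/2$. By the Borel--Cantelli lemma, the convergence of $\cS_j(\varphi)$ therefore implies that $\cU(\varphi)$ has full measure as soon as
\begin{equation}\label{tail}
\lambda\left\{s\in[0,1]\;:\;T(s,n)>n\Phi\right\}\ll\frac{(\log\Phi)^j}{\Phi}
\qquad\mbox{for all large $n$ and $\Phi$.}
\end{equation}

\subsection{Non--metrical point of view}

A \emph{prong} of length $\eps<\ell/2$ is a closed horizontal straight path of length $\eps$ with one end in $\Sigma$. There are $O(1)$ of them. The first lemma replaces an arbitrary ball with a prong, and a long segment with a closed curve.

\begin{lem}\label{curve}
Let $n$ be large and $\eps:=1/(4n)$. If $T(s,n)>n\Phi$, there are a prong $I$ of length $\eps$ and a simple closed curve $c\subset X\setminus I$, non--zero in the homology of $X$, such that
\[
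\int_c|dx-s\,dy|\le\frac{6}{n\Phi}\cdotp
\]
\end{lem}

\begin{proof}
Set $R:=n\Phi/3$, and assume first that every segment of height $R$ in direction $(s,1)$ meets every prong of length $\eps$. Given a ball of radius $1/n$, take in it a horizontal segment $I'$ of length $2\eps$ and slide $I'$ in direction $(s,1)$. It meets $\Sigma$ after a height at most $R$. Indeed, its centre would otherwise meet a prong, and at that moment the sliding segment would contain the whole prong, end in $\Sigma$ included.

When it first meets $\Sigma$, the sliding segment contains a prong. Any segment of height $2R$ meets this prong in its upper half, and hence meets $I'$. Thus $T(s,n)\le2\sqrt2R<n\Phi$, a contradiction.

Some segment $J$ of height $R$ therefore misses a prong $I$. From each point of $J$, draw to the right a horizontal path of length $2/R$. All but finitely many of these paths avoid $I\cup\Sigma$. Counted with multiplicity, they sweep an area $2>1$, so that one of them returns to $J$. Stop it at its first return and close it up along $J$. The resulting curve $c$ is simple, has non--zero holonomy, and satisfies $\int_c|dx-s\,dy|\le 2/R$.
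\end{proof}

Fix now a prong $I$ of length $\eps\le\ell/(2g+2)$. A simple closed curve in $X\setminus I$ is \emph{essential} if it is not null--homotopic in $X$. Cutting $X$ along $I$ produces a compact, locally CAT(0) surface, in which an essential curve $c$ has a polygonal geodesic representative. If its sides are the vectors $(x_i,y_i)$, set
\[
H_s(c):=\sum_i|x_i-sy_i|\qquad\mbox{and}\qquad V(c):=\sum_i|y_i|.
\]
Two standard facts will be used (see~\cite[\S24]{Str} and~\cite[\S2]{DLR}; the present setting reduces to that of closed surfaces upon gluing a slit torus along the cut).
\begin{itemize}
\item[(G1)] The numbers $H_s(c)$ and $V(c)$ are the infima of $\int|dx-s\,dy|$ and of $\int|dy|$ over the homotopy class of $c$ in $X\setminus I$.
\item[(G2)] Any finite union of disjoint essential curves can be isotoped in $X\setminus I$ to a polygonal position in which both integrals are arbitrarily close to these infima.
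\end{itemize}
The definitions give at once
\begin{equation}\label{lip}
|H_s(c)-H_{s'}(c)|\le|s-s'|\,V(c)\le H_s(c)+H_{s'}(c).
\end{equation}
Also, $\ell\le H_s(c)+(1+|s|)V(c)$, whence
\begin{equation}\label{Vlarge}
V(c)\ge\eps\qquad\mbox{whenever } H_s(c)\le\eps\mbox{ for some }|s|\le 2g.
\end{equation}

A compact connected subsurface $U\subsetneq X$ is \emph{anchored} if its interior contains $I$ and all its boundary curves are essential. Its \emph{level} is $m(U):=-\chi(U)$. Neither $U$ nor any component of its complement is a disc, so that $0\le m(U)\le 2g-2$ and $U$ has at most $2g$ boundary curves. Define $H_s(U)$ and $V(U)$ by summing over these curves. Inequalities~(\ref{lip}) remain true for $U$.

\begin{lem}\label{surgery}
Let $U$ and $U'$ be anchored, with $H_s(U)+H_s(U')<\eps$, and let $\delta>0$. There is an anchored subsurface $Z$ such that
\[
H_s(Z)\le H_s(U)+H_s(U')+\delta,\qquad V(Z)\le V(U)+V(U')+\delta,\qquad m(Z)\le\min\{m(U),m(U')\}.
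\]
If moreover $m(Z)=m(U)=m(U')$, then every boundary curve of $U$ or of $U'$ is isotopic in $X\setminus I$ to a boundary curve of $Z$.
\end{lem}

\begin{proof}
By (G2), it may be assumed that $\partial U$ and $\partial U'$ are transverse, that their integrals are as close as desired to the infima, and in particular that $\int_{\partial U\cup\partial U'}|dx-s\,dy|<\eps$. Let $Z$ be the component of $U\cap U'$ containing $I$. Since $\partial Z\subset\partial U\cup\partial U'$, the first two inequalities follow from (G1) once $Z$ is known to be anchored.

Suppose that a boundary curve of $Z$ bounds a closed disc $D\subset X$. A primitive of $dx-s\,dy$ on $D$ is harmonic and oscillates by less than $\eps$ on $\partial D$, hence on $D$. It would vary by $\eps$ along $I$, so $I$ lies outside $D$, and so does the interior of $Z$. On the other hand, a component of $X\setminus U$ meeting $D$ would lie in $D$, and its boundary curves would not be essential. Thus $D\subset U$, and likewise $D\subset U'$. This gives $D\subset Z$, which is absurd. Hence $Z$ is anchored.

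Shrink $Z$ slightly into the interior of $U$. Then $\chi(U)=\chi(Z)+\sum\chi(W)$, where $W$ runs over the components of the closure of $U\setminus Z$. None of them is a disc, so that $m(Z)\le m(U)$. In case of equality they are all annuli. Each of them meets $\partial Z$ because $U$ is connected, so every boundary curve of $U$ is joined to $\partial Z$ by an annulus avoiding $I$. The same applies to $U'$.
\end{proof}

\subsection{Metrical point of view}

For $x>0$ and $0\le m\le2g-2$, set
\[
E_m(x):=\left\{s\;:\;|s|\le 2g-m\ \mbox{ and }\ H_s(U)\le x\mbox{ for some anchored $U$ with }m(U)\le m\right\},
\]
and let $E_{-1}(x):=\emptyset$. The next estimate is the key to Theorem~\ref{general}. Induction on the complexity of subsurfaces with short boundary goes back to~\cite{KMS}, and bounded overlap arguments of this kind appear in~\cite{KM,MW}. Requiring the subsurfaces to contain $I$ is what allows only one logarithm to be lost at each level.

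\begin{prop}\label{key}
For all $x>0$, with an implicit constant depending only on $g$,
\[
\lambda\left(E_m(x)\right)\ll\frac{x}{\eps}\left(\log\left(2+\frac{\eps}{x}\right)\right)^m.
\]
\end{prop}

\begin{proof}
The proof is by induction on $m$, outer measure being used where needed. The claim is trivial if $x>\eps/5$, so assume that $x\le\eps/5$.

\paragraph{Step 1: a stopping rule.}
Let $s\in E_m(x)\setminus E_{m-1}(5x)$. Choose an anchored $U_s$ of level $m$ with $H_s(U_s)\le x$, and let $V_s:=V(U_s)$. Say that $z>0$ is \emph{free} for $s$ if there is no anchored $W$ such that
\[
m(W)<m,\qquad V(W)\le3V_s\qquad\mbox{and}\qquad H_s(W)\le5z.
\]
The number $x$ is free for $s$. Let $z(s)$ be the largest free number of the form $2^jx\le\eps/5$ with $j\ge0$, and set
\[
K_s:=\left[s-\frac{z(s)}{V_s},\;s+\frac{z(s)}{V_s}\right].
\]
By~(\ref{Vlarge}), $K_s\subset[-(2g-m+1),\,2g-m+1]$. If $z(s)\le\eps/10$, then $2z(s)$ is not free. The subsurface $W$ which witnesses this satisfies $H_{s'}(W)\le10z(s)+3z(s)$ for all $s'\in K_s$, by~(\ref{lip}). Hence
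\begin{equation}\label{inclusion}
K_s\subset E_{m-1}(13z(s))\qquad\mbox{whenever } z(s)\le\eps/10.
\end{equation}

\paragraph{Step 2: bounded overlap.}
Fix $z$ and let $F_z$ be the set of those $s$ for which $z(s)=z$. Let $s,s'\in F_z$ be such that $K_s\cap K_{s'}\ne\emptyset$, with $V_{s'}\le V_s$, say. Then $|s-s'|\le2z/V_{s'}$, so that $H_s(U_{s'})\le x+2z$ and
\[
H_s(U_s)+H_s(U_{s'})\le4z<\eps.
\]
Lemma~\ref{surgery} provides an anchored $Z$ with $H_s(Z)\le5z$, $V(Z)\le3V_s$ and $m(Z)\le m$. As $z$ is free for $s$, necessarily $m(Z)=m$. Consequently, any boundary curve of $U_s$ can be made disjoint from any boundary curve of $U_{s'}$ by an isotopy in $X\setminus I$.

For $s\in F_z$, let $c_s$ be the isotopy class of a boundary curve of $U_s$ with $V(c_s)\ge V_s/(2g)$. For each class $c$ arising in this way, select one $s\in F_z$ with $c_s=c$ and write $K(c):=K_s$. Then $\lambda(K(c))\ge z/(gV(c))$. There are at most $3g-2$ distinct and pairwise disjoint classes of essential curves in $X\setminus I$. By the previous paragraph, no point lies in more than $3g-2$ of the intervals $K(c)$.

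\paragraph{Step 3: summation.}
By~(\ref{lip}), the set $\{s\in F_z:c_s=c\}$ has diameter at most $2x/V(c)$. Therefore
\[
\lambda(F_z)\le\sum_c\frac{2x}{V(c)}\le2g\,\frac{x}{z}\sum_c\lambda(K(c))\le6g^2\,\frac{x}{z}\,\lambda\Big(\bigcup_cK(c)\Big).
\]
For the single value $z>\eps/10$, the right--hand side is $O(x/\eps)$. For the other values, use~(\ref{inclusion}). This gives
\[
\lambda\left(E_m(x)\right)\ll\lambda\left(E_{m-1}(5x)\right)+\frac{x}{\eps}+\sum_{z=2^jx\le\eps/10}\frac{x}{z}\,\lambda\left(E_{m-1}(13z)\right).
\]
If $m=0$, only the middle term remains. If $m\ge1$, the sum has $O(\log(2+\eps/x))$ terms, and each term on the right is $O\big((x/\eps)(\log(2+\eps/x))^{m-1}\big)$ by the induction hypothesis.
\end{proof}

\begin{proof}[Proof of the convergent part of Theorem~\ref{general}]
Let $T(s,n)>n\Phi$, and let $\eps$, $I$ and $c$ be as in Lemma~\ref{curve}. The curve $c$ is non--separating, so the complement $U$ of a thin annulus around it is anchored. By (G1), $H_s(U)\le12/(n\Phi)=48\eps/\Phi$. Thus $s$ lies in the set $E_{2g-2}(48\eps/\Phi)$ attached to one of the $O(1)$ prongs. Proposition~\ref{key} yields~(\ref{tail}) with $j=2g-2$.
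\end{proof}

The divergent part rests on the following result (Theorems~1.7 and~1.9 in the arXiv version of~\cite{MTW}; for the torus, this is Khintchine's theorem). There is $a>0$ such that, if $L\psi(L)$ decreases and $\sum_L L\psi(L)=\infty$, then almost every $\theta$ lies within $\psi(L)$ of the direction of a cylinder of area at least $a$ and of circumference $L$, for arbitrarily large $L$.

\begin{proof}[Proof of the divergent part of Theorem~\ref{general}]
Let $B>2/a$ be a large constant, and apply this result to $\psi(L):=1/(2B^2L^2\varphi(BL))$. Given one of the cylinders obtained, set $n:=BL$. Its width exceeds $2/n$. The segment of length $2n\varphi(n)$ issued from its core in direction $\theta$ stays within distance $2n\varphi(n)\psi(L)=1/n$ of the core.

If this segment met every ball of radius $1/n$, then $X$ would be covered by at most $nL+1$ balls of radius $3/n$ centred on the core. Their total area is $O(1/B+1/n^2)$, which is less than one. Hence $T(\theta,n)\ge2n\varphi(n)$ for arbitrarily large $n$.
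\end{proof}

Corollary~\ref{loglaw} follows on taking $\varphi(n)=\log n\,(\log\log n)^{\alpha}$ for large $n$, since $\cS_j(\varphi)$ then converges exactly when $\alpha>j+1$.

\section{Proofs of the results related to lattice surfaces}\label{seclattice}

In this section, $X$ is a lattice surface. Write $a_t(x,y):=(e^tx,e^{-t}y)$ and $u_s(x,y):=(x-sy,y)$. The direction $(s,1)$ of $X$ is the vertical direction of $u_sX$. The coordinates of vectors $v$ and $v_j$ are denoted by $(x,y)$ and $(x_j,y_j)$, and $\sigma(v):=x/y$.

\subsection{Some auxiliary results}

Let $\Lambda$ consist of the holonomy vectors $\pm v$ of the shortest saddle connection in each periodic direction.

\begin{lem}\label{facts}
The set $\Lambda$ is a finite union of $\Gamma$--orbits, and there is $A\ge1$ such that the following hold.
\begin{itemize}
\item[1.] Every cylinder parallel to $v\in\Lambda$ has area at least $1/A$ and circumference between $|v|$ and $A|v|$.
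\item[2.] If $v,w\in\Lambda$ are not parallel, then $|v\wedge w|\ge1/A$. In particular, the numbers $\sigma(v)$ with $v\in\Lambda$ and $0<y<2Q$ are $1/(4AQ^2)$--separated.
\item[3.] For each $v\in\Lambda$ there is an affine automorphism (a multi--twist) which preserves every cylinder parallel to $v$ and has derivative $w\mapsto w+\kappa(v\wedge w)v$ for some $\kappa\ne0$.
\item[4.] For $\eta>0$, the surfaces of the $\SL$--orbit of $X$ with no saddle connection shorter than $\eta$ form a compact subset of $\SL/\Gamma$.
\item[5.] For $w\in\Lambda$ and an interval $K\subset[0,1]$, the number of $v\in\Gamma w$ with $Q\le y<2Q$ and $\sigma(v)\in K$ is asymptotic to $c_w\lambda(K)Q^2$ as $Q\to\infty$, where $c_w>0$ does not depend on $K$.
\end{itemize}
\end{lem}

\begin{proof}
The finiteness statement and points 1, 3 and 4 are standard consequences of~\cite{Vee}. Point 2 follows from point 1 upon enlarging $A$, because a saddle connection transverse to $v$ crosses a whole cylinder parallel to $v$. Point 5 is the equidistribution of discrete lattice orbits in the plane; see~\cite{BNRW}.
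\end{proof}

Note also that, if two non--parallel cylinders meet, then every closed geodesic of one of them crosses the other from side to side.

\subsection{Non--metrical point of view}

Given $s$ and a small $\eta>0$, the \emph{excursion} of $\pm v\in\Lambda$ is the interval
\[
\left\{t\in\R\;:\;e^{-t}|y|<\eta\ \mbox{ and }\ e^t|x-sy|<\eta\right\}.
\]
By Lemma~\ref{facts}, the excursions of non--parallel vectors are disjoint when $2\eta^2<1/A$. If $t$ lies in no excursion, then $a_tu_sX$ has no saddle connection shorter than $\eta$.

\begin{lem}\label{excursions}
Let $k\ge1$ be such that no sequence of length $k+1$ is obstructed. There are $\eta,L>0$, depending only on $X$ and $k$, with the following property. If a horizontal segment $I$ of length $\eps\le1$ and a vertical segment $J$ of length $R$ are disjoint in $u_sX$, then
\begin{itemize}
\item[(i)] the interval $[\log(1/\eps),\log R]$ meets at most $k$ excursions;
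\item[(ii)] each of its subintervals which meets no excursion has length at most $L$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Assume that times $t_1<\dots<t_{k+1}$ of this interval lie in the excursions of pairwise non--parallel vectors $v_1,\dots,v_{k+1}$. On $X_j:=a_{t_j}u_sX$, the holonomy of any cylinder parallel to $v_j$ has coordinates at most $A\eta$ in absolute value. The width of such a cylinder is thus at least $1/(2A^2\eta)$, which exceeds $4A\eta$ for small $\eta$. Let $N(h)$ be the set of points of $u_sX$ joined to $I$ by a vertical segment of length at most $h$.

On $X_1$, the segment $I$ has length at least $1$. Also, $v_1$ is not horizontal, since $t_1\ge0$ and $\eta<\ell$. Choose a point $p$ near the middle of $I$ lying in a cylinder $C_1$ parallel to $v_1$, of holonomy $(\alpha,\beta)$, and unroll $C_1$ into a strip. The two triangles with vertices $p$, $p\pm(\alpha,0)$, $p\pm(\alpha,\beta)$ lie on opposite sides of the closed geodesic through $p$, so one of them lies in the strip. Its horizontal side is part of $I$ and its hypotenuse covers that geodesic. Hence a closed geodesic of $C_1$ lies in $N(A\eta e^{t_1})$.

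Suppose next that a closed geodesic of a cylinder $C$ parallel to $v_j$ lies in $N(h)$, and let $C'$ be a cylinder parallel to $v_{j+1}$ which meets $C$. On $X_{j+1}$, the vertical coordinate of $v_j$ is less than $\eta$ in absolute value. By point 2 of Lemma~\ref{facts}, its horizontal coordinate is larger than $\eta$ in absolute value. The geodesic contains an arc crossing $C'$. In the strip covering $C'$, the lifts of this arc are thus cut out by parallel lines of slope at most $1$ in absolute value, whose vertical spacing is at most $2A\eta$. From any point of the strip, one of the two vertical segments of length $2A\eta$ stays in the strip, and so meets one of these lifts. Therefore $C'\subset N(h+2A\eta e^{t_{j+1}})$.

The directions of $v_1,\dots,v_{k+1}$ are not obstructed. By induction, every cylinder parallel to $v_{k+1}$ lies in $N(2(k+1)A\eta R)$, which is contained in $N(R/4)$ for small $\eta$. The middle third of $J$ meets one of these cylinders, so $J$ meets $I$. This is a contradiction.

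(ii) Fix $\eta$ and assume that no $L$ works. Taking the midpoints of longer and longer subintervals, one obtains surfaces $Y_i$ in the orbit of $X$ which carry disjoint horizontal and vertical segments of lengths at least $e^i$, and such that $a_tY_i$ has no saddle connection shorter than $\eta$ for $|t|\le i$. By point 4 of Lemma~\ref{facts}, along a subsequence, $Y_i=h_iY$ with $h_i$ tending to the identity. No $a_tY$ has a saddle connection shorter than $\eta$, so $Y$ has no vertical saddle connection.

Along a further subsequence, parts of the two segments converge in $Y$ to a horizontal geodesic of length one and to a complete vertical geodesic. The latter contains an infinite trajectory, which is dense and therefore crosses the former at a regular interior point. This crossing persists for large $i$, which is again a contradiction.
\end{proof}

In the opposite direction, an obstructed sequence produces many pairs of disjoint cylinders.

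\begin{lem}\label{chains}
Assume that there is an obstructed sequence of length $k\ge2$. Then there is $w_1\in\Lambda$ with the following property. To each $v_1\in\Gamma w_1$ with $y_1>0$ and each $\mathbf m=(m_1,\dots,m_{k-1})\in\N^{k-1}$, one can attach $v_2,\dots,v_k\in\Lambda$ so that
\begin{itemize}
\item[(a)] $y_{j+1}\ge y_j$, $\ y_{j+1}\asymp m_jy_j$ and $|v_j\wedge v_{j+1}|\ll1$ for $1\le j<k$;
\item[(b)] the tuple $(v_1,\dots,v_k)$ determines $\mathbf m$;
\item[(c)] some cylinder parallel to $v_1$ is disjoint from some cylinder parallel to $v_k$.
\end{itemize}
\end{lem}

\begin{proof}
Let $w_1,\dots,w_k\in\Lambda$ span the directions of the sequence, and let $C$ and $C'$ be cylinders which are not linked. Let $f_j$ be a multi--twist in the direction of $w_j$, with derivative $P_j$. Then $P_jw_{j+1}=w_{j+1}+c_jw_j$ with $c_j\ne0$. Write $w_{j+1}=\alpha_jw_j+\beta_jw_{j-1}$ for $2\le j<k$, and set $\alpha_1=\beta_1=0$. After replacing $f_j$ with one of its powers, $c_j\ge2(|\alpha_j|+|\beta_j|+1)$.

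Given $v_1$, fix an affine automorphism $G$ whose derivative $\gamma$ sends $w_1$ to $v_1$. Composing it with a power of $f_1$, arrange that the second coordinate of $\gamma w_2$ lies in $[0,c_1y_1)$. Define $v_j:=\gamma P_1^{m_1}\cdots P_{j-1}^{m_{j-1}}w_j$. Then $v_j\wedge v_{j+1}=w_j\wedge w_{j+1}$, and
\[
v_2=\gamma w_2+c_1m_1v_1,\qquad v_{j+1}=(c_jm_j+\alpha_j)v_j+\beta_jv_{j-1}\quad(2\le j<k).
\]
These relations give (b). By induction they also give $c_jm_jy_j/2\le y_{j+1}\le2c_jm_jy_j$, whence (a).

Let $W_1$ be the closure of $C$, and let $W_{j+1}$ be the union of the closures of those cylinders parallel to $w_{j+1}$ which meet $W_j$. Then $W_j\subset W_{j+1}$ and $f_j(W_j)=W_j$. Since $C$ is not linked to $C'$, the cylinder $C'$ is disjoint from $W_{k-1}$. With $F:=f_1^{m_1}\circ\dots\circ f_{k-1}^{m_{k-1}}$, one has $F^{-1}(C)\subset W_{k-1}$. The cylinders $G(C)$ and $GF(C')$ are therefore disjoint, which is (c).
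\end{proof}

\subsection{Metrical point of view}

The next statement is of Borel--Bernstein type: the expansion of $s$ must reach a prescribed state, here the orbit $\Gamma w_1$, and then have large partial quotients. Adiceam~\cite{Adi} used this device, with a residue class as the state and one large partial quotient, to prove a Khintchine type law for uniform approximation under congruence constraints.

\begin{prop}\label{divergence}
If there is an obstructed sequence of length $k\ge2$ and if $\cS_{k-1}(\varphi)=\infty$, then $\cU(\varphi)$ is null.
\end{prop}

\begin{proof}
Fix an interval $K\subset[0,1]$ of positive length. Implicit constants will not depend on $K$. Set
\[
Q_i:=2^i,\qquad n_i:=6A^2Q_i,\qquad\Phi_i:=24A^4\varphi(n_i),\qquad p_i:=(\log\Phi_i)^{k-1}/\Phi_i,
\]
so that $\sum p_i=\infty$. A \emph{chain of order $i$} is a tuple $(v_1,\dots,v_k)$ given by Lemma~\ref{chains} for which
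\[
Q_i\le y_1<2Q_i,\qquad\sigma(v_1)\in K\qquad\mbox{and}\qquad m_1\cdots m_{k-1}\le\Phi_i.
\]
For such a chain, set $y_{k+1}:=Q_i\Phi_i$, so that $y_k\ll y_{k+1}$. Its \emph{window} is the interval
\[
B:=\left\{s\;:\;|s-\sigma(v_k)|\le1/(y_ky_{k+1})\right\}.
\]
Let $N_i(s)$ be the number of chains of order $i$ whose window contains $s$.

\paragraph{Step 1: windows force slow filling.}
Let $s\in B$, and let $D$ and $D'$ be disjoint cylinders parallel to $v_1$ and $v_k$ respectively. The horizontal width of $D'$ is at least $1/(A^2y_k)$. The trajectory in direction $(s,1)$ issued from the core of $D'$ thus stays in $D'$ up to height $Q_i\Phi_i/(2A^2)=2n_i\varphi(n_i)$. The width of $D$ is at least $1/(A^2|v_1|)\ge2/n_i$, so $D$ contains a ball of radius $1/n_i$. Hence $T(s,n_i)>n_i\varphi(n_i)$. It is therefore enough to prove that the set $\mathcal W$ of those $s$ with $N_i(s)>0$ for infinitely many $i$ has measure $\gg\lambda(K)$ in $K$. The Lebesgue density theorem then completes the proof.

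\paragraph{Step 2: first moment.}
A window has length $\asymp1/(Q_i^2\Phi_i\,m_1\cdots m_{k-1})$. For a fixed $v_1$, these lengths add up to $\asymp p_i/Q_i^2$. By point 5 of Lemma~\ref{facts}, for all $i$ large enough in terms of $K$,
\begin{equation}\label{first}
\int N_i\asymp\lambda(K)\,p_i.
\end{equation}

\paragraph{Step 3: few approximants.}
Let $s\in B$. By (a), $|\sigma(v_j)-\sigma(v_{j+1})|\ll1/(y_jy_{j+1})$, and so
\begin{equation}\label{approx}
|x_j-sy_j|\ll1/y_{j+1}\qquad(1\le j\le k).
\end{equation}
Call $v\in\Lambda$ an \emph{approximant} of $s$ if $y>0$ and $|x-sy|\le C_0/y$. By~(\ref{approx}), the constant $C_0$ can be fixed so that all the vectors of any chain whose window contains $s$ are approximants of $s$. By point 2 of Lemma~\ref{facts}, there are $O(1)$ approximants in each dyadic range of $y$. If $v\ne v_j$ is an approximant with $y_j\le y\le y_{j+1}$, then
\[
1/A\le|v\wedge v_j|\le y\,|x_j-sy_j|+y_j\,|x-sy|\ll y/y_{j+1}+y_j/y,
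\]
so that $y\asymp y_j$ or $y\asymp y_{j+1}$. It follows that $s$ has only $O(1)$ approximants with $Q_i\le y\ll Q_i\Phi_i$.

This has two consequences. First, $N_i\ll1$ everywhere. Second, if $N_i(s)>0$, then $N_{i'}(s)>0$ for only $O(1)$ indices $i'$ with $Q_i\le Q_{i'}\le Q_i\Phi_i$. Thus
\begin{equation}\label{near}
\sum_{i'\,:\;Q_i\le Q_{i'}\le Q_i\Phi_i}\int N_iN_{i'}\ll\int N_i.
\end{equation}

\paragraph{Step 4: second moment.}
Assume now that $Q_{i'}>Q_i\Phi_i$. A window $B$ of order $i$ then has length $\gg Q_{i'}^{-2}$. By~(\ref{approx}), a window of order $i'$ lies within $O(Q_{i'}^{-2})$ of $\sigma(v_1')$, where $v_1'$ is the first vector of its chain. By separation, only $O(\lambda(B)Q_{i'}^2)$ vectors $v_1'$ give rise to windows meeting $B$. Step 2 shows that $\int_BN_{i'}\ll\lambda(B)p_{i'}$, whence $\int N_iN_{i'}\ll p_{i'}\int N_i$.

Let $N:=\sum_{i_0\le i\le i_1}N_i$ and $p:=\sum_{i_0\le i\le i_1}p_i$, with $i_0$ large. Together with~(\ref{first}) and~(\ref{near}), the last estimate gives $\int N\asymp\lambda(K)p$ and $\int N^2\ll\lambda(K)(p+p^2)$. By the Cauchy--Schwarz inequality, $\lambda\{N>0\}\gg\lambda(K)$ as soon as $p\ge1$. Now let $i_1$, and then $i_0$, tend to infinity. As $N_i$ is supported within $O(Q_i^{-2})$ of $K$, one obtains $\lambda(\mathcal W\cap K)\gg\lambda(K)$.
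\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{lattice}]
If $\varphi(n)=\log n\,(\log\log n)^{2g}$ for large $n$, then $\cS_{2g-2}(\varphi)$ converges and $\cS_j(\varphi)$ diverges for all $j\ge2g-1$. Theorem~\ref{general} and Proposition~\ref{divergence} then show that no sequence of length at least $2g$ is obstructed. Hence $k=k(X)\le2g-1$. The divergent part of the theorem is Proposition~\ref{divergence} if $k\ge2$, and is contained in Theorem~\ref{general} if $k=1$.

It remains to prove~(\ref{tail}) with $j=k-1$. Let $T(s,n)>n\Phi$ with $n$ and $\Phi$ large. Then $u_sX$ contains a horizontal segment of length $1/(2n)$ disjoint from a vertical segment of length $R:=n\Phi/2$. By Lemma~\ref{excursions}, the interval $[\log2n,\log R]$ is covered, up to gaps of length at most $L$, by the successive excursions of vectors $v_1,\dots,v_r$, where $1\le r\le k$. Choose the signs so that $y_j\ge0$. The excursion of $v_j$ runs from $\log(y_j/\eta)$ to $\log(\eta/|x_j-sy_j|)$. Moreover $y_1\gg1$, because $|v_1|\ge\ell$ while $|x_1-sy_1|<\eta$, and $\eta$ may be taken less than $\ell/2$.

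Let $Q_j$ be the power of $2$ with $Q_j\le y_j<2Q_j$, and set $Q_{r+1}:=R$. Then
\[
1\ll Q_1\ll n\ll Q_2\le\dots\le Q_r\ll R,\qquad|s-\sigma(v_j)|\ll\frac{1}{Q_jQ_{j+1}}\quad(1\le j\le r).
\]
Fix $r$ and the $Q_j$. By separation, there are $O(Q_1^2)$ choices for $v_1$. Given $v_j$, the number $\sigma(v_{j+1})$ lies within $O(1/(Q_jQ_{j+1}))$ of $\sigma(v_j)$, which leaves $O(Q_{j+1}/Q_j)$ choices for $v_{j+1}$. There are thus $O(Q_1Q_r)$ tuples, and each confines $s$ to an interval of length $O(1/(Q_rR))$. The total measure is $O(Q_1/R)$.

The sum of this quantity over the powers of two $Q_1\ll n$ is $O(1/\Phi)$, and there are $O((\log\Phi)^{r-1})$ choices for $Q_2,\dots,Q_r$. Since $r\le k$, this proves~(\ref{tail}).
\end{proof}

\section{Some applications}\label{secappli}

The first application concerns billiards. Let $P$ be a polygon whose angles are rational multiples of $\pi$, and let $X$ be its unfolding~\cite{KZ}. Define $T_P(\theta,n)$ as the supremum of the lengths of the billiard paths which avoid the vertices, miss some ball of radius $1/n$ in $P$, and have directions in the orbit of $\theta$ under the linear reflections in the sides.

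\begin{coro}
Theorem~\ref{general} and Corollary~\ref{loglaw} hold for $T_P$, with $g$ the genus of $X$.
\end{coro}

\begin{proof}
The folding map $X\to P$ is onto and does not increase distances, and each of the above paths lifts to a segment in direction $\theta$. Thus $T_P\le T$, which gives the convergent part. Conversely, take the segment constructed in the proof of the divergent part of Theorem~\ref{general}, and move it slightly so that its image avoids the vertices. This image stays within distance $2/n$ of a closed path of length $L$. The same covering argument, applied in $P$, shows that it misses a ball of radius $1/n$ when $B$ is large.
\end{proof}

The second application concerns square--tiled surfaces. The \emph{staircase} with $b\ge2$ squares is built from unit squares $S_1,\dots,S_b$ by placing $S_{j+1}$ to the right of $S_j$ when $j$ is odd and above it when $j$ is even. Each row and each column is then closed up into an annulus. The horizontal and vertical gluings are two involutions whose product is a $b$--cycle, and their commutator is conjugate to the square of this cycle. There is thus one vertex if $b$ is odd and there are two if $b$ is even, so the genus is $\lceil b/2\rceil$.

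\begin{prop}\label{stairs}
A surface tiled by $b\ge2$ squares satisfies $k(X)\le b-1$, and equality holds for the staircase.
\end{prop}

\begin{proof}
Take an obstructed sequence of length $k$, and let $W_1\subset\dots\subset W_k$ be as in the proof of Lemma~\ref{chains}. Then $W_k\ne X$, since $W_k$ misses $C'$. If $W_j=W_{j+1}$, the boundary of this set lies in the saddle connections of two distinct directions and is therefore finite. This would force $W_j=X$. All the inclusions are thus strict. Since the area of a cylinder is an integer when the squares have area one, $k\le b-1$.

For the staircase, the case $b=2$ is then clear. If $b\ge3$, all the vertices are cone points. The columns and rows are cylinders $C_0,\dots,C_b$, alternately vertical and horizontal, and two distinct ones meet exactly when their indices are consecutive. Consider the alternating sequence of $b-1$ directions which starts with the vertical one. It links $C_0$ only to cylinders $C_j$ with $j\le b-2$, whereas $C_b$ is parallel to its last term. This sequence is therefore obstructed.
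\end{proof}

Thus, in almost every direction on the staircase with $b$ squares, the inequality
\[
T(\theta,n)\le n\log n\,(\log\log n)^{\alpha}
\]
holds for all large $n$ if, and only if, $\alpha>b-1$. The choice $b=2g$ shows that the exponent in Corollary~\ref{loglaw} cannot be lowered in any genus. For $b=3$, the staircase is the L--shaped surface, and the critical exponent is $2$, against $1$ for the torus which it covers.

\end{document}
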